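\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\An}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ep}{\epsilon}
\newcommand{\tD}{\tilde{D}}
\newcommand{\oB}{\overline{B}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LFPP}{\fa_\ep^{-1}D_h^\ep}
\newcommand{\xic}{\xi_{\mathrm{crit}}}
\newcommand{\around}{\text{around }}
\newcommand{\across}{\text{across }}
\DeclareMathOperator{\Len}{Len}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
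\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{A Power-Law Rate of Convergence for\\ Liouville First Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D_h^\ep$ be Liouville first passage percolation (LFPP) with parameter $\xi>0$, let $\fa_\ep$ be its median crossing length, and let $D_h$ be the Liouville quantum gravity metric. Devlin proved that $\LFPP\to D_h$ almost surely in the subcritical phase. We prove almost sure convergence for every $\xi>0$, with a relative error of at most a power of $\ep$ for distances between connected sets. The convergence is locally uniform at a power-law rate in the subcritical phase, and at a logarithmic rate at criticality. We also prove that $\fa_\ep=c_*\ep^{1-\xi Q}(1+O(\ep^\theta))$, which confirms a prediction of Ding and Gwynne.
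\end{abstract}

\tableofcontents

\section{Introduction}

In \emph{Liouville quantum gravity} (LQG), Euclidean length is formally weighted by $e^{\xi h}$, where $\xi>0$ and $h$ is a Gaussian free field (GFF). Since $h$ is only a distribution, the corresponding metric has to be built by approximation. In this paper $h$ is the whole-plane GFF, $h_r(z)$ is its average over the circle of radius $r$ about $z$, and $h_1(0)=0$. Put $p_t(z)=\frac1{2\pi t}e^{-|z|^2/2t}$ and $h_\ep^*=h*p_{\ep^2/2}$. \emph{Liouville first passage percolation} (LFPP) is the metric
\[
D_h^\ep(z,w)=\inf_{P\colon z\to w}\int_0^1e^{\xi h_\ep^*(P(t))}|P'(t)|\,dt,
\]
with $P$ ranging over piecewise $C^1$ paths. Let $\fa_\ep$ be the median of the least $D_h^\ep$-length of a left-right crossing of $[0,1]^2$. By \cite[Proposition 1.1]{DGtight}, there is $Q=Q(\xi)>0$ with
\begin{equation}\label{eq:Q}
\fa_\ep=\ep^{1-\xi Q+o(1)}.
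\end{equation}
The equation $Q(\xi)=2$ has a unique solution $\xic\approx0.41$. We have $Q>2$ in the \emph{subcritical} phase $\xi<\xic$, and $Q<2$ in the \emph{supercritical} phase $\xi>\xic$.

For $\xi<\xic$, the metrics $\LFPP$ converge locally uniformly in probability to the \emph{LQG metric} $D_h$. This was shown by Gwynne and Miller \cite{GMuniq}, building on \cite{DDDF,DFGPS,GMlocal,GMconf}. Ding and Gwynne \cite{DGuniq}, building on \cite{DGtight,Pfe}, obtained convergence in probability for all $\xi>0$ in the \emph{lower semicontinuous topology}. In this topology, $d_n\to d$ means that $\liminf d_n(z_n,w_n)\ge d(z,w)$ whenever $(z_n,w_n)\to(z,w)$, and that for each $(z,w)$ some such sequence has $d_n(z_n,w_n)\to d(z,w)$. Both proofs combine tightness with uniqueness of subsequential limits, and neither gives a rate.

The closest earlier result is due to Devlin \cite[Theorem 1.1]{Dev}, who proved that the convergence is almost sure when $\xi<\xic$. His proof improves the constant in the approximate bi-Lipschitz comparison of \cite{DGconst} to $1+\delta$, for each fixed $\delta>0$. He has since established the coordinate change formula for all conformal maps at once \cite{Dev26}. We extend Devlin's convergence theorem to all $\xi>0$ and replace $\delta$ by a power of $\ep$.

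A \emph{continuum} is a compact connected set. A pair of continua is \emph{$s$-admissible} if both lie in the ball $B_{1/s}(0)$, and their Euclidean diameters and mutual distance are at least $s$.

\begin{thm}\label{thm:main}
For each $\xi>0$ there is $\theta>0$ such that almost surely, for all sufficiently small $\ep$ and all $\ep^\theta$-admissible pairs $K_1,K_2$,
\[
\left|\LFPP(K_1,K_2)-D_h(K_1,K_2)\right|\le\ep^\theta D_h(K_1,K_2).
\]
In particular, $\LFPP\to D_h$ almost surely in the lower semicontinuous topology.
\end{thm}

For $\xi>\xic$ the metric $D_h$ takes the value $\infty$, so locally uniform convergence is impossible. It holds in all other cases.

\begin{thm}\label{thm:uniform}
Let $\xi\le\xic$. Almost surely, for each compact $K\subset\CC$, as $\ep\to0$,
\[
\sup_{z,w\in K}\left|\LFPP(z,w)-D_h(z,w)\right|=
\begin{cases}
O(\ep^\theta)\text{ for some }\theta=\theta(\xi)>0,&\xi<\xic,\\
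O((\log\ep^{-1})^{-b})\text{ for every }b<\xi/4,&\xi=\xic.
\end{cases}
\]
The implicit constants are random.
\end{thm}

\begin{thm}\label{thm:constants}
For each $\xi>0$ there are $c_*,\theta>0$ such that $\fa_\ep=c_*\ep^{1-\xi Q}(1+O(\ep^\theta))$ as $\ep\to0$.
\end{thm}

Ding and Gwynne determined $\fa_\ep$ up to a power of $\log\ep^{-1}$ in \cite[Theorem 1.11]{DGconst}, and predicted there that $\fa_\ep\sim c_*\ep^{1-\xi Q}$. Theorem 1.2 of \cite{Dev} states that the power of the logarithm can be arbitrarily small if $\xi<\xic$. Locally uniform convergence of critical LFPP, even in probability, was left open in \cite[Remark 1.10]{DGcrit}, where the logarithmic uncertainty in $\fa_\ep$ is named as a major obstacle. Kavvadias \cite{Kav} recently proved locally uniform convergence in probability for a different approximation of the critical metric, by the subcritical LQG metrics.

\begin{rmk}
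Our exponents are not explicit, and we do not determine the best ones. The two types of rate in Theorem \ref{thm:uniform} cannot be improved, however. By scaling, the error on $B_\ep(0)$ alone is $\ep^{\xi Q+o(1)}$ in probability. At criticality, for $b>3\xi/4$, there are arbitrarily close points with $D_h(z,w)\ge(\log|z-w|^{-1})^{-b}$ \cite[Proposition 1.8]{DGcrit}. For $\ep=|z-w|^{1/2}$ the segment $[z,w]$ has $\LFPP$-length at most $\ep^{1-o(1)}$, so the critical bound fails for every $b>3\xi/4$.
\end{rmk}

\subsection{Properties of the LQG Metric}\label{sec:inputs}

We write $d(\cdot,\cdot;U)$ for the infimum of $d$-lengths of paths contained in $U$. For an annulus $A$, $d(\across A)$ is the distance between its boundary circles, and $d(\around A)$ is the infimum of lengths of loops in $A$ separating them. The following facts hold for all $\xi>0$. For I--IV, see \cite[Section 1.3]{DGuniq}. They remain true if a continuous function is added to $h$.

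\begin{enumerate}[label=\Roman*.]
\item \textbf{Length space.} Almost surely, $D_h$ is a lower semicontinuous length metric with values in $[0,\infty]$.
\item \textbf{Locality.} For deterministic open $U$, $D_h(\cdot,\cdot;U)$ is determined by $h|_U$.
\item \textbf{Weyl scaling.} Almost surely, for all continuous $f$, the $D_{h+f}$-length of a path is the integral of $e^{\xi f}$ against its $D_h$-length.
\item \textbf{Coordinate change.} For fixed $r>0$ and $z\in\CC$, almost surely $D_h(r\cdot+z,r\cdot+z)=r^{\xi Q}D_{h(r\cdot+z)}$.
\item \textbf{Tightness} \cite[Section 4]{DGtight}. For a fixed annulus, the $\LFPP$-distances across and around it, and their reciprocals, are tight as $\ep\to0$. The corresponding $D_h$-distances are positive and finite.
\item \textbf{Geodesics} (\cite{Pfe}, \cite[Section 2]{DGconf}). Almost surely, any two points at finite distance are joined by a $D_h$-geodesic. Two fixed points $u,v$ are almost surely joined by exactly one geodesic $P_{uv}$.
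\item \textbf{Confluence} \cite[Theorem 1.7]{DGconf}. Fix $u$. Let $\cB_s^\bullet(u)$ be the closed $D_h$-ball of radius $s$ about $u$, together with the points it separates from $\infty$. Almost surely, for all $0<t<s$, the leftmost geodesics from $u$ to points of $\partial\cB_s^\bullet(u)$ have only finitely many restrictions to $[0,t]$. We use this only for geodesics that are unique between their endpoints, and these are leftmost.
\end{enumerate}

\subsection{Outline of the Proof}

Fix $m>0$. We show that either LFPP distances are at most $m+\ep^\theta$ times LQG distances, or LQG distances are at most $m^{-1}+\ep^\theta$ times LFPP distances (Proposition \ref{prop:main}). Since $m$ is arbitrary, the ratio of the two is then concentrated in a window of polynomial size.

The proof starts with a local version of this alternative that has no error term. Using confluence, we construct a configuration in which an LFPP geodesic and an LQG geodesic must meet at two well-separated points. The ratio of the two distances between these points is either at most $m$ or at least $m$. So, for one of the metrics, geodesics through the configuration contain a segment on which the desired inequality holds exactly.

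We next use Cameron--Martin shifts to show that a long geodesic passes through such a configuration at a positive fraction of the scales around most of its points. It follows that these segments cover all but a polynomially small part of its length. A crude comparison, losing a factor $\ep^{-o(1)}$, suffices for the rest. Section \ref{sec:proofs} deduces the three theorems.

Several ideas come from earlier work. Finding a shortcut for one of two metrics, and steering a geodesic towards it with a bump function, is the strategy of the uniqueness proofs \cite{GMuniq,DGuniq}. In lattice first passage percolation, such modifications go back to \cite{BK}. Trapping a geodesic between geodesics that merge from both sides is used in \cite{MQ,GPS}. The crude comparison is that of \cite{DGconst}, and the passage from a sequence to all $\ep$ follows \cite{Dev}. What produces the rate is the exact alternative of Lemma \ref{lem:dichotomy}, together with the accumulation over scales in Section \ref{sec:mainproof}.

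\section{Preliminaries}

\subsection{Notation}

We write $B_r(X)$ for the open Euclidean $r$-neighbourhood of $X$, $\oB_r(X)$ for its closure, and $\An_{a,b}(z)=B_b(z)\setminus\oB_a(z)$. The centre is omitted when it is $0$. Diameters are Euclidean unless stated otherwise. A loop \emph{surrounds} the points in the bounded components of its complement. Squares are axis-parallel, and an \emph{integer square} is a closed square with corners in $\ZZ^2$.

The positive constants $c,C$ may change from line to line, but do not depend on $\ep$. All $\sigma$-algebras are completed. Geodesics are parametrized by length. Geodesics and loops are selected measurably, in a way that is unaffected by adding a constant to the field.

\subsection{Independence Across Concentric Annuli}

\begin{lemma}[{\cite[Lemma 3.1]{GMlocal}}]\label{lem:annuli}
Fix $0<s_1<s_2<1$ and $z\in\CC$. Suppose $r_{k+1}/r_k\le s_1$, and let $E_k$ be an event determined by $h|_{\An_{s_1r_k,s_2r_k}(z)}$ modulo additive constant. Let $N(n)$ be the number of $k\le n$ for which $E_k$ occurs. Consider the implication
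\[
\inf_k\PP[E_k]\ge p\quad\Longrightarrow\quad\PP[N(n)<bn]\le Ce^{-an}\text{ for all }n.
\]
\begin{enumerate}[label=(\alph*)]
\item Given $a>0$ and $b\in(0,1)$, it holds for some $p<1$ and $C$.
\item Given $p>0$, it holds for some $a,b,C>0$.
\end{enumerate}
The constants depend only on the given parameters and on $s_1,s_2$.
\end{lemma}

From now on $g$ denotes a whole-plane GFF normalized by $g_8(0)=0$. For $f\in C_c^\infty(B_8)$ and $\Xi\ge0$, the Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\EE[\Xi(g)]=\EE\big[\Xi(g+f)e^{-(g,f)_\nabla-(f,f)_\nabla/2}\big].
\end{equation}
By Cauchy--Schwarz, $\PP[g+f\in E]\ge e^{-(f,f)_\nabla}\PP[g\in E]^2$. The same holds for a zero-boundary GFF. Put $\cF=\sigma(g|_{\CC\setminus B_2})$.

\begin{lemma}\label{lem:insert}
Given $p,q\in(0,1)$, there is $p'>0$ with the following property. If $H\in\sigma(g|_{B_1})$ and $\PP[H]\ge p$, then $\PP[H\mid\cF]\ge2p'$ with probability at least $1-q$.
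\end{lemma}

\begin{proof}
On $B_2$, the field is an $\cF$-measurable harmonic function plus an independent zero-boundary GFF. Choose $M$ so that the harmonic function is bounded by $M$ on $B_{3/2}$ with probability at least $1-\min(q,p/2)$. For at least one harmonic function obeying this bound, the conditional probability of $H$ is at least $p/2$. The difference of any two such functions agrees on $B_1$ with an element of $C_c^\infty(B_2)$ whose Dirichlet energy is bounded in terms of $M$. Now apply the inequality after \eqref{eq:CM}.
\end{proof}

\subsection{Localized LFPP and Rescaling}

We localize as in \cite{DGconst}. Fix a smooth radial $\psi\colon\CC\to[0,1]$, equal to $1$ on $B_{1/2}$ and to $0$ off $B_1$. Let $\hat h_\ep^*$ be the convolution of $h$ with the probability density proportional to $\psi(z/(\ep\log\ep^{-1}))p_{\ep^2/2}(z)$. Let $\tD_h$ be $\fa_\ep^{-1}$ times the LFPP metric built from $\hat h_\ep^*$. We suppress its dependence on $\ep$.

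\begin{lemma}\label{lem:gauss}
For every $N$, with probability $1-O(\ep^N)$, the following hold on $B_{1/\ep}$:
\[
|h_\ep^*-\hat h_\ep^*|\le\ep,\qquad|h_{\ep'}^*-h_\ep^*|\le\log(1/\ep)\log(\ep/\ep')\quad\text{for all }\ep'\in[\ep/2,\ep].
\]
\end{lemma}

\begin{proof}
The first difference is the convolution of $h$ with a kernel of integral zero, each of whose Schwartz seminorms decays faster than any power of $\ep$. It is thus a stationary Gaussian field, and the variances of the field and its derivatives decay equally fast. The Sobolev and Markov inequalities give the first bound.

The field $(z,t)\mapsto t\partial_th_t^*(z)$ is smooth and Gaussian, and its law is invariant under translations in $z$ and dilations of $(z,t)$. Its supremum over $B_\ep(z)\times[\ep/2,\ep]$ therefore has a Gaussian tail that does not depend on $z$ or $\ep$. A union bound over $O(\ep^{-4})$ balls and integration in $t$ give the second bound.
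\end{proof}

For $r\in[\ep^{1/2},\ep^{-1/2}]$ we have, uniformly by \eqref{eq:Q},
\begin{equation}\label{eq:beta}
\beta_r:=r^{1-\xi Q}\fa_{\ep/r}/\fa_\ep=\ep^{o(1)}.
\end{equation}
Take $g=h(r\cdot+z)-h_{8r}(z)$. Under $x\mapsto rx+z$, the metrics $D_h$ and $\beta_r^{-1}\tD_h$ pull back to $r^{\xi Q}e^{\xi h_{8r}(z)}$ times $D_g$ and $\tD_g^r$, respectively. Here $\tD_g^r$ is $\fa_{\ep/r}^{-1}$ times the LFPP metric of $g$ with the rescaled localized kernel. We call $D_g$ and $\tD_g^r$ the \emph{unit-scale metrics}. Statements about them ``for small $\ep$'' are uniform in $r$.

The radius of the rescaled kernel tends to zero. By Lemma \ref{lem:gauss}, with probability tending to one, $\tD_g^r$-lengths in a given bounded set are $1+o(1)$ times $\fa_{\ep/r}^{-1}D_g^{\ep/r}$-lengths. So property V holds for both unit-scale metrics. Applying it to finitely many small annuli gives the following. For each $\rho>0$ there are $c,C>0$ such that, for small $\ep$ and with probability as close to one as we wish:
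\begin{enumerate}[label=(T\arabic*)]
\item every path in $B_7$ of diameter at least $\rho$ has length at least $c$;
\item there are finitely many loops of diameter at most $\rho$ and total length at most $C$ that together surround every point of $\oB_6$.
\end{enumerate}

We also have, for $d\in\{D_h,\tD_h\}$ and small $\ep$,
\begin{equation}\label{eq:shield}
\PP\big[2d(\around\An_{r,2r}(z))<d(\across\An_{3r,4r}(z))\big]\ge c,
\end{equation}
and likewise with the annuli interchanged. This follows from V and \eqref{eq:CM}, by adding a function that is large near one annulus and zero near the other. For $D_h$ it holds for all $r>0$.

\subsection{Small Loops}

\begin{lemma}\label{lem:chain}
Let $V$ be a closed square and $K,C_1,C_2\subset V$ continua, where $C_1$ and $C_2$ meet $K$ and have diameter greater than $2s$. Let $\sigma_1,\dots,\sigma_n$ be loops of diameter at most $s$ and of finite length for one of our metrics. Suppose each point of $K$ is surrounded by one of them. Then $C_1$ and $C_2$ either intersect or are joined by a path in $V\cap\bigcup_k\sigma_k$ of length at most $\sum_k\Len(\sigma_k)$.
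\end{lemma}

\begin{proof}
Let $Z=V\cap\bigcup_k\sigma_k$. It is compact for the metric in question, so that metric induces the Euclidean topology on $Z$. A continuum of finite one-dimensional Hausdorff measure is arcwise connected, and the length of an arc equals its Hausdorff measure. So, assuming $C_1\cap C_2=\emptyset$, it suffices to find a component of $Z$ that meets both.

If there is none, then $C_1\cup Z\cup C_2$ splits into disjoint compact sets $X_1\supset C_1$ and $X_2\supset C_2$. The points of $V$ equidistant from $X_1$ and $X_2$ separate $C_1$ from $C_2$ in $V$. Since a square is unicoherent, one component $\gamma$ of this set does so too. Then $\gamma$ meets $K$ and avoids the loops, so it is surrounded by one loop and lies in a square of side $s$. Removing that square from $V$ leaves a connected set meeting both $C_1$ and $C_2$, a contradiction.
\end{proof}

In particular, two non-degenerate continua in $V$ are at finite distance within $V$. The Arzel\`a--Ascoli theorem and lower semicontinuity give a shortest path in $V$ between them, which we call a \emph{geodesic in $V$}.

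A radius $r\in8^{\ZZ}$ is \emph{$A$-regular at $z$} if
\[
d'(\around\An_{3r,6r}(z))<A\,d(\across\An_{r,3r}(z))\quad\text{for all }d,d'\in\{D_h,\beta_r^{-1}\tD_h\}.
\]
For $\delta'<\delta$, a unit-scale metric has \emph{property $\sL(C,\delta,\delta')$ at $x$} if the following holds. Whenever a path of length at most $C$ joins $\oB_{\delta'}(x)$ to $\partial B_\delta(x)$, some loop in $B_\delta(x)$ of length at most $\delta$ surrounds $\oB_{\delta'}(x)$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}[label=(\alph*)]
\item For $\alpha\in(0,1/4]$ there is $A>1$ such that the following event $\Omega_\ep(\alpha)$ has probability $1-O(\ep)$: every $z\in B_{1/\ep}$ has at least $\frac\alpha5\log\ep^{-1}$ radii in $[\ep^{2\alpha},\ep^\alpha]$ that are $A$-regular.
\item Given $C,\delta,q>0$, there is $\delta'\in(0,\delta)$ such that for small $\ep$ and $r\in[\ep^{1/4},1]$, with probability at least $1-q$, both unit-scale metrics have property $\sL(C,\delta,\delta')$ at every point of $\oB_5$.
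\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ep^{1/2}\le r_-<r_+\le1$. For $r\in[r_-,r_+]$, consider the inequalities defining regularity with the annuli $\An_{4r,5r}(z)$ and $\An_{3r/2,5r/2}(z)$. They imply regularity at each point of $B_{r_-/4}(z)$. They are determined by $h|_{\An_{r,6r}(z)}$ modulo constant, and by V they hold with probability close to one if $A$ is large. By Lemma \ref{lem:annuli}(a), for each $N$ we can choose $A$ so that at least $\frac15\log(r_+/r_-)$ radii satisfy them, except with probability $O((r_-/r_+)^N)$.

Part (a) follows with $N=4/\alpha$ and a union bound over $O(\ep^{-3})$ balls. For (b), use $N=5$, the interval $[rs^2,rs]$ and $O(s^{-4})$ balls, where $s<\delta/6$ is small, and put $\delta'=s^2$. A path as in property $\sL$ crosses at least $\frac15\log s^{-1}$ disjoint annuli belonging to regular radii. One of them yields a loop of length at most $5AC/\log s^{-1}$, which is less than $\delta$ for small $s$.
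\end{proof}

The next lemma says that geodesics spend little time in small balls. Compare \cite[Section 3]{DGconf}.

\begin{lemma}\label{lem:time}
For $\alpha\in(0,1/4]$ there is $c>0$ such that the following holds on $\Omega_\ep(\alpha)$ for small $\ep$. Let $d\in\{D_h,\tD_h\}$. Let $P\colon[0,T]\to V$ be a $d$-geodesic in a square $V\subset B_{1/\ep}$ between continua $K_1,K_2$ whose diameters and mutual distance exceed $100\ep^\alpha$.
\begin{enumerate}[label=(\alph*)]
\item For $z\in V$, any two times at which $P$ is in $\oB_{\ep^{2\alpha}}(z)$ differ by at most $\ep^c\,d(\across\An_{\ep^{2\alpha},3\ep^\alpha}(z))$, and hence by at most $\ep^cT$.
\item $P$ spends time at most $2\ep^cT$ in $B_{\ep^{2\alpha}}(K_1\cup K_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $P$ visits $\oB_{\ep^{2\alpha}}(z)$. Let $t_1$ and $t_2$ be its first and last times in $\oB_\rho(z)$, and put $\tau(\rho)=t_2-t_1$. For a regular radius $r$, write $x_r=d(\across\An_{r,3r}(z))$.

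Take $\rho=3r$ and apply Lemma \ref{lem:chain} to $K=V\cap\oB_{3r}(z)$, $C_1=K_1\cup P[0,t_1]$ and $C_2=K_2\cup P[t_2,T]$. Minimality of $P$ gives $\tau(3r)\le Ax_r$. One endpoint of $P$ is outside $\oB_{3r}(z)$, so $\tau(3r)\ge\tau(r)+x_r$. Therefore $\tau(r)\le(1-1/A)\tau(3r)$. Iterating over the regular radii, and using $\tau(3r)\le Ax_r$ at the largest, proves (a).

For $z\in K_1$ the same argument works with $t_1$ replaced by $0$. For $z\in K_2$ it works with $t_2$ replaced by $T$. This proves (b).
\end{proof}

\section{Setup for Theorem \ref{thm:main}}

This section is devoted to the following alternative.

\begin{prop}\label{prop:main}
There are $\theta,\ep_0>0$ with the following property. Let $\ep<\ep_0$ and $m_0>0$. For at least one of the two triples
\[
(d,d',m)=(D_h,\tD_h,m_0),\qquad(d,d',m)=(\tD_h,D_h,1/m_0),
\]
every deterministic integer square $V\subset B_{1/\ep}$ and $\ep^{1/100}$-admissible pair $K_1,K_2\subset V$ satisfy
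\[
\PP\big[d'(K_1,K_2;V)\le(m+\ep^\theta)\,d(K_1,K_2;V)\big]\ge1-\ep^\theta.
\]
\end{prop}

No constant in this section depends on $m_0$. This will let us choose $m_0$ as a function of $\ep$.

\subsection{A Tree of Geodesics}

\begin{lemma}\label{lem:tree}
With positive probability there is a tree $\Gamma\subset\CC$ with ten leaves $u_i,v_j$, $-2\le i,j\le2$, with the following properties. It consists of a non-trivial arc, a subtree joining the $u_i$ to one end of the arc, and a subtree joining the $v_j$ to the other end. The arc $\Gamma_{ij}\subset\Gamma$ from $u_i$ to $v_j$ is the unique $D_h$-geodesic between these points.
\end{lemma}

\begin{proof}
Fix $u\ne v$ and write $T=D_h(u,v)$. We first show that with positive probability
\begin{equation}\label{eq:notswallowed}
v\notin\cB_{4T/5}^\bullet(u)\quad\text{and}\quad u\notin\cB_{4T/5}^\bullet(v).
\end{equation}
Take an arc from $v$ to $\infty$ that meets $P_{uv}$ only at $v$. Its intersection with the closed $D_h$-ball of radius $4T/5$ about $u$ is closed and misses $P_{uv}$. So it misses $\oB_{2\delta}(P_{uv})$ for small $\delta$. Do the same with $u$ and $v$ interchanged. Now add a function $0\le f\in C_c^\infty(\CC)$ that vanishes on $P_{uv}$ and is very large on $\oB_{2\delta}(P_{uv})\setminus B_\delta(P_{uv})$. This leaves $T$ unchanged and confines both balls to $B_{2\delta}(P_{uv})$, so \eqref{eq:notswallowed} holds for $h+f$. We can take $f$ from a fixed countable family, so absolute continuity proves the claim.

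By IV and VI, $D_h(u,u+s)\to0$ in probability as $s\downarrow0$. Choose deterministic distinct points $u^n\to u$ and $v^k\to v$ for which the convergence almost surely holds in $D_h$ as well. Suppose $x\in\{u,u^1,u^2,\dots\}$, $v\notin\cB_s^\bullet(x)$ and $t<s$. We claim that
\begin{equation}\label{eq:stable}
P_{xv^k}=P_{xv}\text{ on }[0,t]\text{ for all large }k.
\end{equation}
By VII, $P_{xv^k}(t)$ takes finitely many values. If the value $y$ occurs infinitely often, then $D_h(x,v)=t+D_h(y,v)$, by passing to the limit. Uniqueness of $P_{xv}$ gives $y=P_{xv}(t)$, and then \eqref{eq:stable}.

Work on \eqref{eq:notswallowed}. By \eqref{eq:stable} with the roles reversed, $P_{u^nv}$ contains the last two thirds of $P_{uv}$ for large $n$. For large $n$ we also have $v\notin\cB_{3T/4}^\bullet(u^n)$ and $D_h(u,u^n)<T/30$. Fix five such $n$. By \eqref{eq:stable} with $t=0.7T$, there are five $k$ for which all the geodesics $P_{u^nv^k}$ contain the middle third of $P_{uv}$. By uniqueness their union is a tree of the stated form, provided the ten points are leaves.

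They are leaves because a fixed point almost surely does not lie on the geodesic between two other fixed points. Indeed, by Lemma \ref{lem:annuli}(b), the event in \eqref{eq:shield} with the annuli interchanged occurs around that point at arbitrarily small scales.
\end{proof}

\subsection{The Local Alternative}

In this subsection $d$ is one of the unit-scale metrics and $d'$ is the other.

\begin{defn}
A \emph{gadget} consists of numbers $\eta\in(0,1/100)$ and $\ell_{ij}>0$, open sets $O\subset\cT$, and six disjoint continua $\kappa_i^-,\kappa_j^+\subset\oB_{1/4}$ that meet $\partial B_{1/4}$. Here $i,j\in\{-1,0,1\}$. We require that $B_{3\eta}(\cT)\subset B_{1/4}$, and that $B_{10\eta}(O)$ lies in $\cT$ and misses the six continua.

A \emph{$d$-passage of type $(i,j)$} is a path in $B_{2\eta}(\cT)$ from $B_\eta(\kappa_i^-)$ to $B_\eta(\kappa_j^+)$, of $d$-length at most $\ell_{ij}+6\eta$, all of whose subpaths contained in $O$ are $d(\cdot,\cdot;O)$-geodesics. Let $H_{ij}(d,m)$ be the event that:
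\begin{enumerate}[label=(H\arabic*)]
\item some path in $\cT$ of $d$-length at most $\ell_{ij}$ joins $\kappa_i^-$ to $\kappa_j^+$;
\item every $d$-passage of type $(i,j)$ has a subpath in $O$ whose endpoints $x,y$ satisfy $|x-y|\ge\eta$ and $d'(x,y;O)\le m\,d(x,y;O)$.
\end{enumerate}
\end{defn}

For small $\ep$ this event is determined by $g|_{B_1}$.

\begin{lemma}\label{lem:dichotomy}
There are a deterministic gadget and $p>0$ such that, for small $\ep$ and all $m>0$, one of the five events $H_{00}(\tD_g^r,1/m)$ and $H_{ij}(D_g,m)$, $i,j\in\{-1,1\}$, has probability at least $p$.
\end{lemma}

\begin{proof}
\emph{Step 1: choosing the gadget.} Let $\Gamma$ be the tree of Lemma \ref{lem:tree} for $g$. By the Schoenflies theorem for finite trees, after relabelling the leaves, a homeomorphism of the plane provides coordinates $(\sx,\mathsf y)$ in which:
\begin{itemize}
\item $\Gamma\subset[-5,5]\times[-2,2]$, $u_i=(-5,i)$ and $v_j=(5,j)$;
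\item the common arc is $[-1,1]\times\{0\}$, and the two subtrees lie in $\{\sx\le-1\}$ and $\{\sx\ge1\}$;
\item $\Gamma\cap\{|\sx|\ge3/2\}$ consists of ten horizontal segments.
\end{itemize}
In these coordinates let $W=[-2,2]\times[-3,3]$ and $W'=[-3,3]\times[-4,4]$, and let $N_{ij}$ be the open $\frac1{10}$-neighbourhood of $\Gamma_{ij}$. The notation $B_s(\cdot)$ keeps its Euclidean meaning. By scale invariance, with positive probability the coordinate box $[-6,6]^2$ can be taken inside $B_{1/4}$.

By VI and uniqueness, $D_g(u_i,z)+D_g(z,v_j)>D_g(u_i,v_j)$ for $z\notin\Gamma_{ij}$. Lower semicontinuity and compactness give $\delta>0$ and rational numbers $\ell_{ij}>D_g(u_i,v_j)$ such that
\begin{equation}\label{eq:gap}
D_g(x,z)+D_g(z,y)>\ell_{ij}+\delta\quad\text{for }x\in\oB_\delta(u_i),\ y\in\oB_\delta(v_j),\ z\in\partial N_{ij}.
\end{equation}
Take $\delta$ so small that these balls are within coordinate distance $1/20$ of the leaves.

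For $|i|\le1$, follow the horizontal ray leftwards from $u_i$ until it hits $\partial B_{1/4}$, and thicken it slightly within $\oB_{1/4}$. This gives a continuum $\kappa_i^-$ that is a neighbourhood of $u_i$, misses $W'$, and meets $\Gamma$ only in $B_\delta(u_i)$. Define $\kappa_j^+$ symmetrically, keeping the six sets disjoint. Choose an open $O\supset W$ with closure in the interior of $W'$. Then choose a thin neighbourhood $\cT$ of $W'\cup\Gamma$ and a small rational $\eta<\delta/7$, so that we have a gadget and
\[
B_{2\eta}(\cT)\cap B_\eta(\kappa_i^-)\subset B_\delta(u_i),\qquad B_{2\eta}(\cT)\cap B_\eta(\kappa_j^+)\subset B_\delta(v_j).
\]
We also take $\eta$ less than the Euclidean distance between $W\cap\{\sx\le-1/2\}$ and $W\cap\{\sx\ge1/2\}$.

All the sets in the gadget can be built from finitely many rational discs. So one deterministic gadget arises in this way on an event $F$ of positive probability. Put $p=\PP[F]/6$.

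\emph{Step 2: passages follow the tree.} It suffices to show that each sequence of parameters $(\ep,r,m)$ with $\ep\to0$ has a subsequence along which, almost surely on $F$, one of the five events holds at all late terms. Choose the subsequence so that, almost surely, $\fa_{\ep/r}^{-1}D_g^{\ep/r}\to D_g$ and the ratio of localized to unlocalized lengths in $B_1$ tends to one.

For $D_g$, the arc $\Gamma_{ij}$ verifies (H1), and \eqref{eq:gap} shows that every passage of type $(i,j)$ stays in $N_{ij}$. Both assertions eventually hold for $\tD_g^r$ too. The second follows from \eqref{eq:gap}, compactness and the $\liminf$ inequality. For the first, there are paths whose endpoints tend to $u_i,v_j$ and whose normalized LFPP lengths tend to $D_g(u_i,v_j)$. The $\liminf$ inequality shows that they eventually avoid $\partial\cT$.

\emph{Step 3: two intersections.} Each passage of type $(i,j)$ now contains a \emph{crossing}: a subpath in $W$ from the left side, near $(-2,i)$, to the right side, near $(2,j)$. Fix one crossing for each passage.

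Consider the crossing of a $D_g$-passage. Before reaching $\{\sx=-1/2\}$, it must hit the arc of $\Gamma$ from $(-2,-2)$ to $(-2,2)$. After its last visit to $\{\sx=1/2\}$, it must hit the corresponding arc on the right. The arc of $\Gamma$ between these two hitting points lies in $O$ and is the unique geodesic between them, so the crossing follows it. Hence the crossing has an initial part in $\{\sx<-1/2\}$ that ends at $(-1,0)$. It also has a final part in $\{\sx>1/2\}$ that starts at $(1,0)$.

Suppose $H_{00}(\tD_g^r,1/m)$ fails, and let $\tilde P$ be the crossing of a passage violating (H2). An initial part with $i=1$ and one with $i=-1$ together separate the two ends of $\tilde P$ in $W$, so $\tilde P$ meets one of them. Therefore, for some $i\in\{-1,1\}$, it meets \emph{every} initial part with that index. Likewise, for some $j\in\{-1,1\}$, it meets every final part with that index.

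Every $D_g$-passage of type $(i,j)$ thus has a subpath in $O$ whose endpoints $x,y$ lie on $\tilde P$ and satisfy $|x-y|\ge\eta$. By the choice of $\tilde P$, we have $\tD_g^r(x,y;O)<mD_g(x,y;O)$. So $H_{ij}(D_g,m)$ holds.
\end{proof}

\subsection{Forcing a Geodesic Through the Gadget}

Fix this gadget and $p$, and put $\ell=\max_{i,j}\ell_{ij}+6\eta$. Let $\delta_0<\eta$ be given by Lemma \ref{lem:regular}(b) with $(C,\delta,q)=(\ell,\eta,p/2)$. Fix an integer $L\ge10/\delta_0$.

Let $(d,d',m)$, $V$, $K_1$ and $K_2$ be as in Proposition \ref{prop:main}. Let $P\colon[0,T]\to V$ be a $d$-geodesic in $V$ from $K_1$ to $K_2$. Let $\mu$ be the image under $P$ of the uniform probability measure on $[0,T]$.

Divide $V$ into squares of side $r=L^{-n}$, said to have \emph{level $n$}. Assign boundary points so that these partitions are nested. The \emph{children} of a square are the squares of the next level inside it, and $z_S$ is the centre of $S$.

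At unit scale, the inequality $d'\le md$ becomes $d'\le m_rd$, where $m_r=m/\beta_r$ if $d=D_h$ and $m_r=m\beta_r$ if $d=\tD_h$. Call a level with $r\in[\ep^{1/10},\ep^{1/20}]$ \emph{favourable} if $\PP[H_{ij}(d,m_r)]\ge p$ for some $(i,j)$. By Lemma \ref{lem:dichotomy}, each level in this range is favourable for at least one of the two triples.

Let $S$ have favourable level, and suppose $\oB_{9r}(z_S)$ misses $K_1\cup K_2$. For the rest of this subsection we use unit-scale coordinates centred at $z_S$, keeping the same names for all rescaled objects. Thus $S$ has closure $[-\frac12,\frac12]^2$, and $K_1,K_2$ have large diameter.

The following event guarantees that $P$ has a useful segment just before it visits a child $S'$. It does not depend on the field near $S'$, so it survives modifications at smaller scales.

\begin{defn}\label{def:cert}
Let $A_0\ge1$. Let $S'$ be a child of $S$ with centre $z'$, and put $Z=\oB_{6/L}(z')$. Using only the metric $d$ in $B_{2\eta}(z')\setminus Z$, select a loop $\sigma$ in this annulus that surrounds $Z$ and has length at most twice the infimum. An \emph{approach} is a path in $V\setminus Z$ from $K_1$ to a point of $\sigma$ that is $d$-shortest among such paths with the same final point.

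Let $E(S')$ be the event that $z'\in B_{1/4}$ and every approach has a subpath $\pi'\subset B_{1/4}$, with endpoints $x,y$, such that:
\begin{enumerate}[label=(\roman*)]
\item $|x-y|\ge\eta$ and $d'(x,y;B_{1/4}\setminus Z)\le m_r\Len(\pi';d)$;
\item the $d$-length of $\sigma$, and that of the approach from the start of $\pi'$ onwards, are at most $A_0\Len(\pi';d)$.
\end{enumerate}
\end{defn}

For small $\ep$, the event $E(S')$ is determined by the field outside $\oB_{5/L}(z')$, modulo constant.

\begin{lemma}\label{lem:force}
For each $q\in(0,1)$ there are $A_0\ge1$ and $\lambda>0$, depending only on $q$ and $\xi$, such that the following holds for small $\ep$. There is an event $G(S)\in\sigma(g|_{\An_{1,9}})$ of probability at least $1-q$ such that every $\Psi\ge0$ determined by $g|_{\CC\setminus\oB_5}$ satisfies
\[
\lambda\,\EE\big[\Psi\,\mu(S)\one_{G(S)}\big]\le\tfrac12\,\EE[\Psi M],\qquad M:=\sum_{S'\text{ child of }S}\mu(S')\one_{E(S')}.
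\]
\end{lemma}

\begin{proof}
Fix $(i,j)$ with $\PP[H_{ij}(d,m_r)]\ge p$, and write $\kappa^-=\kappa_i^-$ and $\kappa^+=\kappa_j^+$. Let $H$ be the event that $H_{ij}(d,m_r)$ occurs and $\sL(\ell,\eta,\delta_0)$ holds at every point of $B_{1/4}$. Then $H\in\sigma(g|_{B_1})$ and $\PP[H]\ge p/2$. Let $p'$ be given by Lemma \ref{lem:insert} for $(p/2,q/2)$.

We will lower the field on $\cT$, and lower it much further along two thin sets leading from the gadget towards $K_1$ and $K_2$.

\emph{Step 1: choosing the parameters.} We define an event $R\in\sigma(g|_{B_8})$ by six conditions. Using V, (T1), (T2) and Lemma \ref{lem:regular}(b), we choose the constants in the order they appear so that each condition fails with probability at most $p'q/12$. The same constants serve for both metrics and all $(i,j)$.

\begin{enumerate}[label=(R\arabic*)]
\item $d(\across\An_{3,4})\ge c_0$, where $c_0<1$, and $d(\around\An_{3,4})<C_0$. Moreover (T2) holds with diameter $1$ and total length $C_0$.
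\item $\sL(C_0+c_0,c_0/4,\delta_1)$ holds on $\partial B_5$.
\end{enumerate}

Let $y^-,y^+\in\An_{4,5}$ have radial projections to $\partial B_5$ at distance at least $\delta_1/2$. Extend $\kappa^\pm$ to a continuum $\cK^\pm$ by attaching an arc across $\An_{1/4,1/2}$, followed by a radial segment from $\partial B_{1/2}$ to $y^\pm$. The two arcs can be taken disjoint, with arguments linear in the radius. Then $\cK^-$ and $\cK^+$ are at distance at least $10\rho$, for some $\rho>0$ independent of $y^\pm$. Take $\rho\le\min(1/L,\delta_1/100)$, and write $\cK=\cK^-\cup\cK^+$.

\begin{enumerate}[label=(R\arabic*),start=3]
\item Paths in $B_7$ of diameter at least $\rho$ have length at least $c_1$.
\end{enumerate}
Choose $\omega\in(0,1)$ with $\omega\ell<\min(c_1,c_0/2,\rho)$, and put $A_0=\max(1,\ell/c_1)$.
\begin{enumerate}[label=(R\arabic*),start=4]
\item $\sL(C_0+c_0,\omega\eta,\delta_2)$ holds on $\partial B_5$.
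\end{enumerate}
Choose a finite set $\mathcal N\subset\An_{4,5}$ such that, for each $x\in\partial B_5$, the convex hull of $\{x\}\cup B_{1/2}$ contains a point of $\mathcal N\cap B_{\delta_2}(x)$. Take $\rho'<\rho/10$ with $B_{3\rho'}(\mathcal N)\subset B_5$.
\begin{enumerate}[label=(R\arabic*),start=5]
\item (T2) holds with diameter $\rho'$ and total length $C_1$.
\end{enumerate}
Choose $\omega'\in(0,\omega)$ with $\omega'C_1\le\omega\eta$. For each pair $y^\pm\in\mathcal N$ as above, fix $f\in C_c^\infty(B_5)$ such that the weight $e^{\xi f}$ takes values in $[\omega',1]$ and is
\begin{equation}\label{eq:weight}
\begin{array}{ll}
=\omega'\text{ on }\oB_{\rho'}(\cK),\quad&\ge\omega\text{ off }B_{2\rho'}(\cK),\\[2pt]
\le\omega\text{ on }\overline{\cT},&=1\text{ off }B_{2\rho'}(\cK)\cup B_\eta(\cT).
\end{array}
\end{equation}
We arrange that each requirement holds on a neighbourhood of the closed set concerned. For small $\ep$ it then also holds for the mollified $f$, which is the function that reweights LFPP.
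\begin{enumerate}[label=(R\arabic*),start=6]
\item $|(g,f)_\nabla|\le C_2$ for each of these finitely many $f$.
\end{enumerate}

Define $G(S)=\{\PP[H\cap R\mid\cF]\ge p'\}$. Lemma \ref{lem:insert} and Markov's inequality for $\PP[R^c\mid\cF]$ give $\PP[G(S)]\ge1-q$. By the Markov property of the GFF, $G(S)\in\sigma(g|_{\An_{1,9}})$. Put
\[
a_k=d(K_k,\oB_5\cap V;V),\qquad\Sigma=a_1+a_2,\qquad J=\{d(K_1,K_2;V\setminus\oB_3)\ge\Sigma+c_0\}.
\]
These are $\cF$-measurable. In Steps 2--4 we prove that on $J\cap H\cap R$, one of the functions $f$ satisfies
\begin{equation}\label{eq:mass}
M(g+f)\ge\frac{\omega c_1}{\Sigma+c_0}.
\end{equation}

\emph{Step 2: a cheap route.} Suppose $\pi_1,\pi_2$ are paths in $V\setminus B_5$ from $K_1,K_2$ to points $x_1,x_2\in\partial B_5$, of total length at most $\Sigma+c_0/2$. Then $\Len(\pi_k)\le a_k+c_0/2$. By (R1) and Lemma \ref{lem:chain}, $a_k\le d(K_k,\oB_6\cap V;V)+C_0$. So $\pi_k$ has length at most $C_0+c_0$ after first hitting $\oB_6$, and (R2) and (R4) provide loops around $x_k$. Moreover,
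\begin{equation}\label{eq:sep}
|x_1-x_2|>\delta_1.
\end{equation}
Otherwise Lemma \ref{lem:chain} and the loop from (R2) would give a path from $K_1$ to $K_2$ in $V\setminus\oB_3$ of length at most $\Sigma+3c_0/4$, contradicting $J$.

Now take $\pi_k$ of length exactly $a_k$. Let $y^-,y^+\in\mathcal N$ be associated with $x_1,x_2$, and let $f$ be the corresponding function. Write $d^f$ for the metric of $g+f$. By convexity, $\cK\subset V$.

Apply Lemma \ref{lem:chain} to $\cK^-\cup[y^-,x_1]$, using the loop from (R4) at $x_1$ and those loops from (R5) that surround a point of $\cK^-$. It joins $K_1\cup\pi_1$ to the path in (H1) at $d^f$-cost at most $2\omega\eta$. Doing the same on the other side gives
\begin{equation}\label{eq:cheap}
d^f(K_1,K_2;V)\le\Sigma+\omega(\ell_{ij}+4\eta).
\end{equation}

\emph{Step 3: every nearly shortest path uses the gadget.} Let $\pi$ be a path in $V$ from $K_1$ to $K_2$ with
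\begin{equation}\label{eq:budget}
\Len(\pi;d^f)\le\Sigma+\omega(\ell_{ij}+6\eta).
\end{equation}
By $J$, it hits $\oB_5$. Let $\pi_0$ be its part between the first and last hits. Then $\Len(\pi_0;d^f)\le\omega(\ell_{ij}+6\eta)<c_1$, and the endpoints of $\pi_0$ are more than $\delta_1$ apart by \eqref{eq:sep}. By (R3), $\pi_0$ stays in $B_6$ and has no subpath of diameter $\rho$ outside $B_{2\rho'}(\cK)\cup B_\eta(\cT)$.

Each endpoint of $\pi_0$ is therefore within $2\rho$ of $\cK^-$ or $\cK^+$. Two points of $\partial B_5$ within $2\rho$ of the same radial segment are less than $8\rho<\delta_1$ apart. So $\pi_0$ visits both $B_{2\rho'}(\cK^-)$ and $B_{2\rho'}(\cK^+)$.

Take a subpath that joins the boundaries of these two sets and avoids both sets. It has diameter at least $9\rho$, so it stays in $B_{2\eta}(\cT)$. Its endpoints are then within $\eta$ of $\kappa^-$ and $\kappa^+$. By \eqref{eq:weight}, its $d$-length is at most $\ell_{ij}+6\eta$.

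Consequently, if all subpaths of $\pi$ in $O$ are $d(\cdot,\cdot;O)$-geodesics, then $\pi$ contains a passage, possibly reversed. It then contains a subpath in $O$ as in (H2).

\emph{Step 4: the events $E(S')$ for $g+f$.} The weight equals $\omega$ on $B_{8\eta}(O)$. So Step 3 applies to the geodesic $P^f$ selected for $g+f$, and $P^f$ meets $O$. Let $x_*$ be its last point in $\oB_{4\eta}(O)$. From $x_*$ it reaches $\partial B_\eta(x_*)$ within $d$-length $\ell$. By $H$, a loop in $B_\eta(x_*)$ of $d^f$-length at most $\omega\eta$ surrounds $\oB_{\delta_0}(x_*)$.

Let $S'$ be any child meeting $\oB_{1/L}(x_*)$. Then $z'\in B_{1/4}$ and
\[
x_*\in Z\subset\oB_{\delta_0}(x_*),\qquad B_\eta(x_*)\subset B_{2\eta}(z')\subset B_{8\eta}(O)\setminus O.
\]
So the loop $\sigma$ of Definition \ref{def:cert} for $g+f$ misses $O$ and has $d^f$-length at most $2\omega\eta$.

Take any approach. Its length exceeds the first hitting time of $\sigma$ by $P^f$ by at most $\omega\eta$. Continue it along the shorter arc of $\sigma$ to the last point of $P^f$ on $\sigma$, and then along $P^f$ to $K_2$. By \eqref{eq:cheap}, the resulting path satisfies \eqref{eq:budget}. The added parts avoid $O$, because the last visit of $P^f$ to $\sigma$ comes after $x_*$. Subpaths of the approach in $O$ are $d(\cdot,\cdot;O)$-geodesics, since $O\subset V\setminus Z$.

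By Step 3, the approach contains a subpath $\pi'\subset O$ as in (H2). Both metrics are multiplied by $\omega$ on $O$, so (i) holds. We have $\Len(\pi';d^f)\ge\omega c_1$, and both lengths in (ii) are at most $\omega\ell$. So (ii) holds, and $E(S')$ occurs for $g+f$.

Finally, $P^f$ spends time at least $\omega c_1$ in $\oB_{1/L}(x_*)$ and has length at most $\Sigma+c_0$. This proves \eqref{eq:mass}.

\emph{Step 5: conclusion.} The first two bounds in (R1) are $\cF$-measurable, so they hold almost surely on $G(S)$. If in addition $P$ meets $S$, then $T\ge\Sigma+c_0$, so $J$ occurs. Lemma \ref{lem:chain}, applied with a loop in $\An_{3,4}$, shows that $P$ spends time at most $C_0$ in $S$. Hence
\begin{align*}
\EE[\Psi\mu(S)\one_{G(S)}]
&\le\EE\Big[\frac{C_0\Psi}{\Sigma+c_0}\one_{J\cap G(S)}\Big]
\le\frac{C_0}{p'}\,\EE\Big[\frac{\Psi}{\Sigma+c_0}\one_{J\cap H\cap R}\Big]\\
&\le\frac{C_0}{p'\omega c_1}\sum_f\EE\big[\Psi(g)M(g+f)\one_{\{|(g,f)_\nabla|\le C_2\}}\big].
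\end{align*}
Since $\Psi(g)=\Psi(g+f)$, formula \eqref{eq:CM} bounds the last line by $C\,\EE[\Psi M]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:mainproof}

We need a covering lemma, which is a one-dimensional form of the fact that mean porous sets are small \cite{KR}.

\begin{lemma}\label{lem:cover}
Let $A\ge1$, and let $\mathcal I$ be a family of closed subintervals of $[0,T]$ with lengths bounded away from zero. There is a finite disjoint subfamily whose uncovered set $U\subset[0,T]$ has the following property. For each $N$, the set of $t\in U$ admitting $N$ disjoint intervals $I\in\mathcal I$ with $I\subset[t-A|I|,t]$ has measure at most $2e^{-cN}T$, where $c=c(A)>0$.
\end{lemma}

\begin{proof}
Repeatedly choose an interval disjoint from those already chosen, with at least half the supremum of the available lengths. The process stops, and each $I\in\mathcal I$ meets a chosen $I'$ with $|I'|\ge|I|/2$. Cut each chosen $I'=[a,b]$ into the pieces $[b-2^{1-k}|I'|,b-2^{-k}|I'|)$, $k\ge1$. Put $A'=4A+2$. For a piece $W$, let $W^*=\{t:W\subset[t-A'|W|,t]\}$, and set $\varphi=\sum_W\one_{W^*}$.

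If $t\in U$ and $I\subset[t-A|I|,t]$, then $I'$ ends in $[t-A|I|,t)$. It has a piece $W$ with $|I|/4\le|W|\le|I|/2$, and $t\in W^*$. For given $t$, each piece arises from at most $2A$ disjoint intervals $I$. So $\varphi\ge N/(2A)$ on the set in the statement.

Each $W^*$ has length at most $A'|W|$. The pieces $W_1$ with $|W_1|\le|W|$ and $W_1^*\cap W^*\ne\emptyset$ have total length at most $2A'|W|$. Expanding $\varphi^k$ and ordering the pieces by length gives $\int\varphi^k\le k!(2A')^kT$. Hence $\int_0^Te^{\varphi/(4A')}\le2T$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We return to the original coordinates. Choose the triple $(d,d',m)$ for which at least half the levels with $r\in[\ep^{1/10},\ep^{1/20}]$ are favourable. This choice does not depend on $V$, $K_1$ or $K_2$. For small $\ep$, the number $n_*$ of favourable levels is at least $\log\ep^{-1}/(50\log L)$.

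Let $V'$ be the union of those squares $S$ of the coarsest favourable level for which $\oB_{9r}(z_S)$ misses $K_1\cup K_2$. It contains $V\setminus B_{\ep^{1/25}}(K_1\cup K_2)$. Write $S_n(x)$ for the square of level $n$ containing $x$.

\emph{Step 1: many events $E$ occur at most points of $P$.} For $x\in V'$, the event $G(S_n(x))$ is determined by $h|_{\An_{r/4,10r}(x)}$ modulo constant. Choose $q$ by Lemma \ref{lem:annuli}(a) with $s_1=1/80$, $s_2=1/2$, $b=1/2$ and $a=200\log L$. Then fix $A_0$ and $\lambda$ by Lemma \ref{lem:force}. A union bound over the smallest squares shows that, with probability $1-O(\ep)$, each $x\in V'$ has at least $n_*/2$ favourable levels at which $G(S_n(x))$ occurs.

For $x\in V'$ define
\[
\Psi_n(x)=\prod_{k<n,\ k\text{ favourable}}\Big(1+\lambda\one_{G(S_k(x))}-\tfrac12\one_{E(S_{k+1}(x))}\Big).
\]
This is constant on each square $S$ of level $n$. Its value there is determined, modulo constant, by the field outside $\oB_{5L^{-n}}(z_S)$. Indeed, for each $k<n$ this ball lies in both $\oB_{L^{-k}}(z_{S_k(x)})$ and $\oB_{5L^{-k-1}}(z_{S_{k+1}(x)})$. Summing Lemma \ref{lem:force} over $S$ shows that $\EE\int_{V'}\Psi_n\,d\mu$ is non-increasing in $n$. So the full product $\Psi_\infty$ satisfies
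\[
\EE\int_{V'}\Psi_\infty\,d\mu\le1.
\]

If $N_G(x)$ of the events $G$ and $N_E(x)$ of the events $E$ in the product occur, then $\Psi_\infty(x)\ge(1+\lambda)^{N_G(x)}2^{-N_E(x)}$. Markov's inequality now gives $c>0$ such that, with probability $1-O(\ep^c)$,
\begin{equation}\label{eq:many}
\mu\{x\in V':N_E(x)<c\log\ep^{-1}\}\le\ep^c.
\end{equation}
Assume from now on that \eqref{eq:many} holds, along with $\Omega_\ep(\alpha)$ for $\alpha=1/4,1/9,1/50$. Lemma \ref{lem:time}(b) with $\alpha=1/50$ gives $\mu(V\setminus V')\le2\ep^c$.

\emph{Step 2: covering by good intervals.} Call $I=[s,t]\subset[0,T]$ \emph{good} if
\[
|P(s)-P(t)|\ge\eta\ep^{1/10}\quad\text{and}\quad d'(P(s),P(t);V)\le m|I|.
\]
Since $P$ is continuous, the lengths of good intervals are bounded away from zero.

Suppose $P(t)$ lies in a child $S'$ of $S$ and $E(S')$ occurs. Then $P$, stopped when it first hits $\sigma$, is an approach. This hit occurs at most $\Len(\sigma;d)$ before time $t$, because $P$ is a geodesic and hits $\sigma$ again after $t$. Definition \ref{def:cert} therefore supplies a good interval $I\subset[t-2A_0|I|,t]$ with $P(I)\subset S\setminus S'$. For fixed $t$, the intervals from different levels have disjoint images, so they are disjoint.

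By Step 1 and Lemma \ref{lem:cover}, there are disjoint good intervals $I_1,\dots,I_J$ whose complement $U$ in $[0,T]$ satisfies $|U|\le C\ep^cT$.

\emph{Step 3: filling the gaps.} Join the endpoints of each $P|_{I_k}$ by a path in $V$ of $d'$-length at most $(m+\ep)|I_k|$. Let $[a,b]$ be one of the gaps before, between or after the $I_k$. It may be a single point.

Set $t_0=a$. Given $t_k$, choose a regular radius $r_k\in[\ep^{1/2},\ep^{1/4}]$ at $P(t_k)$. Let $t_{k+1}$ be the next time $P$ hits $\partial B_{3r_k}(P(t_k))$, or $T$ if there is none. Stop once $t_{k+1}\ge b$. By regularity and \eqref{eq:beta}, there is a loop around $\An_{3r_k,6r_k}(P(t_k))$ of $d'$-length at most
\[
\Lambda\,d(\across\An_{r_k,3r_k}(P(t_k))),\qquad\text{where }\Lambda=\ep^{-o(1)}.
\]
These finitely many loops surround every point of $P[a,b]$. Apart from the last one, their lengths sum to at most $\Lambda(b-a)$.

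The last annulus $\An_{r_k,3r_k}(P(t_k))$ is crossed by $P$ and lies in $\oB_{6\ep^{1/4}}(P(b))$. Apply Lemma \ref{lem:time}(a) at $P(b)$ with $\alpha=1/9$. If a chosen interval $I$ starts at $b$, then $P|_I$ crosses $\An_{\ep^{2/9},3\ep^{1/9}}(P(b))$, so the last loop has length at most $\Lambda\ep^c|I|$. For the final gap the bound is $\Lambda\ep^cT$.

By Lemma \ref{lem:chain}, the loops join the consecutive $d'$-paths to each other and to $K_1,K_2$ within $V$. Therefore
\[
d'(K_1,K_2;V)\le(m+\ep)T+\Lambda|U|+2\Lambda\ep^cT\le(m+\ep^\theta)T
\]
for a suitable $\theta>0$ and all small $\ep$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

We first identify the constant in Proposition \ref{prop:main}. The exponent $\theta>0$ may be decreased finitely many times in this section.

We will use the following observation twice. If $d$ is a lower semicontinuous metric, and metrics $d_n$ satisfy $d_n(B,B')\to d(B,B')$ for all disjoint closed rational discs, then $d_n\to d$ in the lower semicontinuous topology. Indeed, $d(B,B')\to d(z,w)$ as the discs shrink around $z$ and $w$. This gives the $\liminf$ inequality, and a diagonal choice of near-minimizers gives a sequence attaining the limit.

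Let $V_\ep=[-n,n]^2$ with $n=\lfloor1/(2\ep)\rfloor$. By \eqref{eq:shield} and Lemma \ref{lem:annuli}(b), with probability $1-O(\ep^c)$, each of $D_h$ and $\tD_h$ satisfies the inequality in \eqref{eq:shield} for $z=0$ and some $r\in[\ep^{-1/4},\ep^{-1/2}]$. A path between points of $B_{\ep^{-1/4}}$ that leaves $V_\ep$ can then be shortened using a loop in $\An_{r,2r}$. Combining this with Lemma \ref{lem:gauss}, with probability $1-O(\ep^c)$,
\begin{equation}\label{eq:confine}
d=d(\cdot,\cdot;V_\ep)\text{ on }B_{\ep^{-1/4}}\times B_{\ep^{-1/4}},\quad\text{for }d=D_h\text{ and for all }d=D_h^{\ep'},\ \ep'\in[\ep-\ep/(\log\ep)^2,\ep].
\end{equation}

\begin{lemma}\label{lem:fixed}
There is $\theta>0$ such that, for small $\ep$ and each deterministic $\ep^{1/100}$-admissible pair,
\[
\PP\left[\left|\frac{\tD_h(K_1,K_2;V_\ep)}{D_h(K_1,K_2;V_\ep)}-1\right|>\ep^\theta\right]\le\ep^\theta.
\]
The same holds for the ratio $\LFPP(K_1,K_2)/D_h(K_1,K_2)$.
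\end{lemma}

\begin{proof}
Let $X\in(0,\infty)$ be the $D_h$-distance within $[0,1]^2$ between its vertical sides. Choose $f\in C_c^\infty(\CC)$ equal to $1$ near this square and with mean zero on the unit circle. Write $h=h'+\zeta f$, where $\zeta$ is a non-degenerate Gaussian independent of $h'$. By Weyl scaling, $\log X$ is the sum of $\xi\zeta$ and an independent variable, so it has a continuous positive density. Let $\fm$ be the median of $X$.

Apply Proposition \ref{prop:main} with $m_0=(1-\ep^{\theta/2})/\fm$, and suppose its conclusion holds for the first triple. The $\LFPP$-crossing length of $[0,1]^2$ has median $1$. With Lemma \ref{lem:gauss}, this gives
\[
\PP\big[X\ge\fm(1+\tfrac12\ep^{\theta/2})\big]\ge\tfrac12-2\ep^\theta,
\]
which is false for small $\ep$. So the conclusion holds for the second triple. In the same way, for $m_0=(1+\ep^{\theta/2})/\fm$ it holds for the first triple.

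Together with \eqref{eq:confine} and Lemma \ref{lem:gauss}, this proves both assertions with $1/\fm$ in place of $1$. By the observation above, $\LFPP\to D_h/\fm$ almost surely along a subsequence. The limit in probability is $D_h$, so $\fm=1$.
\end{proof}

\subsection{LFPP Scaling Constants}

\begin{proof}[Proof of Theorem \ref{thm:constants}]
Fix disjoint closed discs $K_1,K_2$ and let $r\in[1,2]$. By scaling,
\[
\frac{\LFPP(rK_1,rK_2)}{D_h(rK_1,rK_2)}\quad\text{has the law of}\quad\beta_r\,\frac{\fa_{\ep/r}^{-1}D_h^{\ep/r}(K_1,K_2)}{D_h(K_1,K_2)}.
\]
Lemma \ref{lem:fixed} applies to both fractions, so $\beta_r=1+O(\ep^\theta)$ uniformly in $r$. With $\phi(\ep)=\ep^{\xi Q-1}\fa_\ep$, we have $\beta_r=\phi(\ep/r)/\phi(\ep)$. Summing over dyadic scales gives $|\log\phi(\ep')-\log\phi(\ep)|\le C\ep^\theta$ for all $\ep'<\ep$. Hence $\log\phi$ converges to a finite limit $\log c_*$ at the stated rate.
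\end{proof}

\subsection{Almost Sure Convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first treat all pairs at once for a fixed $\ep$. Take $\theta\le1/100$ as in Lemma \ref{lem:fixed}, and put $b=\theta/20$ and $s=\ep^b$. Consider the closed discs of radius $s$ centred in $s\ZZ^2\cap B_{1/s}$. There are $O(s^{-8})$ pairs of them. So with probability $1-O(\ep^{\theta/2})$, the first ratio in Lemma \ref{lem:fixed} is within $\ep^\theta$ of $1$ for all $\ep^{1/100}$-admissible pairs of these discs, and $\Omega_\ep(b/4)\cap\Omega_\ep(b/9)$ occurs. Work on this event.

Let $K_1,K_2$ be $s^{1/20}$-admissible, and let $\{d,d'\}=\{D_h,\tD_h\}$. Take a $d$-geodesic in $V_\ep$ between $K_1$ and $K_2$, with length $T$ and endpoints $x_1,x_2$. Two discs of our family containing $x_1$ and $x_2$ are joined by a path in $V_\ep$ of $d'$-length at most $(1+2\ep^\theta)T$.

A regular radius in $[s^{1/2},s^{1/4}]$ at $x_k$ gives a loop surrounding the $k$th disc. By Lemma \ref{lem:time}(a) with $\alpha=b/9$, its $d'$-length is at most $\ep^{c-o(1)}T$. The loop meets both $K_k$ and the $d'$-path, so $d'(K_1,K_2;V_\ep)\le(1+\ep^{c'})T$ for some $c'>0$. Both choices of $d$ are allowed. Hence, for a smaller $\theta$, with probability at least $1-\ep^\theta$,
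\begin{equation}\label{eq:all}
\left|\frac{\tD_h(K_1,K_2;V_\ep)}{D_h(K_1,K_2;V_\ep)}-1\right|\le\ep^\theta\quad\text{for all }\ep^\theta\text{-admissible pairs.}
\end{equation}

Let $\ep_n=n^{-a}$ with $a$ large. By Borel--Cantelli, almost surely \eqref{eq:confine}, \eqref{eq:all} and the bounds of Lemma \ref{lem:gauss} hold at $\ep_n$ for all large $n$. Let $\ep\in[\ep_{n+1},\ep_n]$. Then $|h_\ep^*-\hat h_{\ep_n}^*|=O(n^{-1}\log n)$ on $V_{\ep_n}$, and Theorem \ref{thm:constants} gives $\fa_\ep/\fa_{\ep_n}=1+O(n^{-1}+\ep^c)$. Both errors are bounded by a positive power of $\ep$. This proves the estimate, and convergence in the lower semicontinuous topology follows from the observation at the start of this section.
\end{proof}

\subsection{Uniform Convergence}

To pass from discs to points, we need a modulus of continuity for LFPP. For $r\ge\ep$ define
\begin{align*}
Y(z,r)&=\LFPP(\around\An_{r,2r}(z))+\LFPP(\across\An_{r/4,2r}(z)),\\
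Z(z,r)&=D_h(\across\An_{5r/4,7r/4}(z)).
\end{align*}
When $r=\ep$, add to $Y(z,r)$ the internal $\LFPP$-diameter of $\oB_{2r}(z)$.

\begin{lemma}\label{lem:moments}
Fix $N$ and a bounded set of points $z$. For $\ep\le r\le1$ and $t\ge0$,
\[
\EE\big[Y(z,r)^{2/\xi}\one_{\{Y(z,r)>tZ(z,r)\}}\big]\le C_N\,r^{2Q-2}(1+t)^{-N}.
\]
\end{lemma}

\begin{proof}
By Theorem \ref{thm:constants}, $\beta_r$ is bounded for $\ep\le r\le1$. By \cite[Lemma 2.1]{DGcrit}, $\PP[Z(0,1)<1/t]\le Ce^{-c(\log t)^2}$ for $t>3$. So $1/Z(0,1)$ has all moments.

We claim that each moment of $Y(0,1)$ is bounded uniformly in $\ep\in(0,1]$. The argument is that of \cite[Proposition 3.1]{DFGPS}. Fix $k\ge1$ and let $s$ be small. Suppose first that $s\ge\ep^{1/4}$. By V and Lemma \ref{lem:annuli}(a), except with probability $O(s^k)$, each $x\in s^2\ZZ^2\cap B_3$ has a radius $\rho\in[s^2,s]\cap8^{\ZZ}$ with
\[
\tD_h(\around\An_{3\rho,4\rho}(x))\le C_k\,\rho^{\xi Q}e^{\xi h_{8\rho}(x)}.
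\]
Except with probability $O(s^k)$, all these circle averages are at most $C\sqrt k\log s^{-1}$, by the Gaussian tail bound. The union of the $O(s^{-4})$ loops contains both paths needed for $Y(0,1)$. With Lemma \ref{lem:gauss}, we get
\[
\PP\big[Y(0,1)>C_ks^{-C\sqrt k}\big]\le C_ks^k,
\]
where $C$ does not depend on $k$. For $s<\ep^{1/4}$, the same estimate follows from $Y(0,1)\le C\ep^{-1}\exp(\xi\sup_{B_3}h_\ep^*)$ and a Gaussian bound on each of $O(\ep^{-2})$ balls of radius $\ep$. Since $k$ is arbitrary, the claim follows.

By scaling, $(Y(z,r),Z(z,r))=r^{\xi Q}e^{\xi h_r(z)}(\beta_r\bar Y,\bar Z)$. Here $(\bar Y,\bar Z)$ is the pair $(Y(0,1),Z(0,1))$ for the field $h(r\cdot+z)-h_r(z)$ at parameter $\ep/r$. We have $\EE[e^{2h_r(z)}]\le Cr^{-2}$. Weighting the law by $e^{2h_r(z)}$ adds to the rescaled field the function
\[
x\mapsto2\operatorname{Cov}\big(h_r(z),h(rx+z)-h_r(z)\big)=-2\log^+|x|+2\log^+|rx+z|+O(1).
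\]
This function, and its heat kernel mollifications at scales at most $1$, are uniformly bounded on $B_3$. So $\bar Y$ and $\bar Z$ change by bounded factors. The expectation in the statement is thus at most $Cr^{2Q-2}\,\EE[\bar Y^{2/\xi}\one_{\{C\bar Y>t\bar Z\}}]$, and the moment bounds finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We use the known moduli of continuity of $D_h$. Almost surely, on bounded sets, $D_h(z,w)=O(|z-w|^\chi)$ for every $\chi<\xi(Q-2)$ if $\xi<\xic$ \cite[Theorem 1.7]{DFGPS}. If $\xi=\xic$, then $D_h(z,w)=O((\log|z-w|^{-1})^{-b})$ as $|z-w|\to0$, for every $b<\xi/4$ \cite[Theorem 1.7]{DGcrit}.

Take $\theta<1$ as in Theorem \ref{thm:main}. When $|z-w|\ge3\ep^\theta$, that theorem applies to the closed discs of radius $\ep^\theta$ about $z$ and $w$. It therefore suffices to prove the asserted bounds, for each closed disc $K$, for
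\[
\Delta_\ep=\sup\big\{\LFPP(z,w;B_1(K)):z,w\in K,\ |z-w|\le3\ep^\theta\big\}.
\]

Let $\mathcal R=\{\ep,2\ep,4\ep,\dots,r_*\}$, where $r_*$ is the first term exceeding $1000\ep^\theta$. Let $z_r$ be a nearest point of $\frac r{100}\ZZ^2$ to $z$. A crossing in the definition of $Y(z_r,r)$ meets the loops in the definitions of $Y(z_r,r)$ and $Y(z_{r/2},r/2)$. For $r=r_*$ and $|z-w|\le3\ep^\theta$, it also meets the loop of $Y(w_{r/2},r/2)$. Hence
\begin{equation}\label{eq:sum}
\Delta_\ep\le2\sup_{z\in K}\sum_{r\in\mathcal R}Y(z_r,r).
\end{equation}
For each $r$ there are $O(r^{-2})$ possible points $z_r$.

Suppose $Q>2$, and put $\chi=\xi(Q-2)/2$. Lemma \ref{lem:moments} with $t=0$ gives $\PP[\max_zY(z_r,r)>r^\chi]\le Cr^{Q-2}$. So $\Delta_\ep\le C\ep^{\theta\chi}$, except with probability $O(\ep^{\theta(Q-2)})$.

Suppose $Q=2$. Fix $0<b<b'<\xi/4$ and write $n=\log\ep^{-1}$. By Lemma \ref{lem:moments}, for every $N$,
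\[
\PP\big[Y(z_r,r)>n^{-2}+n^{b'-b}Z(z_r,r)\big]\le C_N\,r^2\,n^{4/\xi-N(b'-b)}.
\]
There are $O(n)$ scales. So none of these events occurs, except with a probability that decays faster than every power of $n$. The annuli defining $Z(z_r,r)$, $r\in\mathcal R$, are disjoint, and each separates $z$ from $z+2r_*$. By \eqref{eq:sum},
\[
\Delta_\ep\le Cn^{-1}+2n^{b'-b}\sup_{z\in K}D_h(z,z+2r_*)=O(n^{-b}).
\]

In both cases the exceptional probabilities are summable along $\ep_k=\exp(-k^{1/3})$. Moreover $\log(1/\ep_k)\log(\ep_k/\ep_{k+1})\to0$. By Lemma \ref{lem:gauss} and Theorem \ref{thm:constants}, almost surely $\Delta_\ep\le2\Delta_{\ep_k}$ for all large $k$ and all $\ep\in[\ep_{k+1},\ep_k]$. This completes the proof.
\end{proof}

\end{document}
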